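\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{assumption}{Assumption}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newcommand{\ep}{\varepsilon}
\newcommand{\IR}{\mathbb R}
\newcommand{\IE}{\mathbb E}
\newcommand{\IP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\sC}{\mathsf C}
\newcommand{\sD}{\mathsf D}
\newcommand{\one}{\mathbf 1}
\newcommand{\les}{\lesssim}

\begin{document}

\title[The Landau limit in a random Coulomb field]
{The Landau Limit and the Coulomb Logarithm for a Particle in an Unscreened Random Coulomb Field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the motion of a classical particle among fixed, Poisson distributed point charges in $\IR^3$ converges, in the weak coupling limit, to the diffusion governed by the linear Landau equation. The interaction is the exact Coulomb force, with no cutoff at small or large distances. The Coulomb logarithm is that of the ratio of the mean free path to the Landau length.
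\end{abstract}

\maketitle

\section{Introduction}

An electron in a plasma, or a star in a cluster, changes direction mainly through many weak deflections by distant bodies. If these are treated as independent binary collisions, the mean square deflection is an integral over impact parameters which diverges logarithmically. Landau \cite{La} cut off the integral and obtained a diffusion in velocity. Its coefficient contains the logarithm of the ratio of the cutoffs, the Coulomb logarithm.

The independence of the collisions is far from evident. Much of the logarithm comes from impact parameters larger than the distance between the bodies, and there a great many collisions are in progress at once. Chandrasekhar \cite{Ch} placed the upper cutoff at the interparticle distance, while Cohen, Spitzer and Routly \cite{CSR} argued that larger distances contribute in full. The basic model for the question is the Lorentz plasma, in which the scatterers are fixed. For this model we derive Landau's equation from Newton's.

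\subsection{The rescaled Lorentz plasma}
Let $n$ be the number density of the charges. Let $\ell_0$ be the Landau length, the distance at which the interaction energy equals twice the typical kinetic energy. Weak coupling means $n\ell_0^3\ll1$. Define the mean free path $\ell_*$ by $n\ell_0^2\ell_*\log(\ell_*/\ell_0)=1$, and put
\[
\ep=\ell_0/\ell_*,\qquad \lambda=\log(1/\ep),\qquad \mu=n\ell_*^3=\frac1{\ep^2\lambda}.
\]
We measure lengths in units of $\ell_*$ and velocities in units of the typical speed. The positions $c$ of the charges then have density $\mu$. Their values are denoted by $q_c$, and $\langle\cdot\rangle$ is the average over these values. Put
\[
G(x)=\frac{\ep}{|x|},\qquad K=-\nabla G,\qquad \omega=\sum_cq_c\delta_c,\qquad \tilde\omega=\omega-\mu\langle q\rangle\,dc .
\]
The equation of motion is
\begin{equation}\label{newton}
\dot x_t=v_t,\qquad \dot v_t=K*\tilde\omega(x_t)=\lim_{R\to\infty}\int_{|c|<R}K(x_t-c)\,\tilde\omega(dc).
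\end{equation}
The limit exists by martingale convergence, because $K$ and its derivatives are square integrable at infinity. The subtracted term is the usual neutralizing background. It is absent if $\langle q\rangle=0$.

\subsection{The spectrum of the medium}
If $\langle q^2\rangle=1$, the potential has the spectral density $16\pi^2\lambda^{-1}|\xi|^{-4}$. This is a power law $|\xi|^{-2H-3}$ of the kind considered by Fannjiang and S{\o}lna \cite{FS} for waves in turbulence. The exponent is $H=1/2$, exactly the value at which their limit of infinite outer scale ceases to exist. Each octave of lengths between $\ep$ and $1$ contributes the same amount, of order $1/\lambda$, to the diffusion of the velocity. The scales below the interparticle distance $\mu^{-1/3}\approx\ep^{2/3}$ account for only one third of the total.

\subsection{White noise scaling}
We have to show that the force along the trajectory acts as a white noise. We take the method from \cite{FS}, where it rests on the perturbed test functions of \cite{Kur,Ku}. A test function is corrected by the conditional expectation of the medium ahead, integrated in the direction of propagation. A conservation law then reduces the errors to moments of the medium alone. In \cite{FS} this is the conservation of the $L^2$-norm, and here it is Liouville's theorem.

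The method of \cite{FS} needs an integrable correlation coefficient, and the Coulomb field has no such property. It is analytic away from the charges, so its values in any open set determine the whole configuration. Nor can the far field be removed by Gronwall's inequality, since small errors are amplified at every close encounter.

We overcome this in three steps. First we add a Gaussian potential whose size is a high power of $\ep$. It masks all but finitely many multipole moments of any distant group of charges, and these moments have a smooth density. Next we use this weak substitute for mixing to build a corrector with a separate time lag for each scale. Finally we remove the Gaussian potential, by showing that its effect on the trajectory can be reproduced by minute displacements of the charges.

\section{Formulation and main results}

\subsection{Martingale formulation}
For $v\ne0$, a vector field $\psi(v)$ and a function $f(v)$, define
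\[
\sD(v)=\frac{2\pi}{|v|}\Big(I-\frac{v\otimes v}{|v|^2}\Big),\qquad
\cM\psi=\nabla_v\cdot(\sD\psi),\qquad
\cL f=\cM\nabla f=\frac{2\pi}{|v|^3}\Delta_{S^2}f .
\]
The \emph{Landau diffusion} is the continuous process $z_t=(x_t,v_t)$ such that $\dot x_t=v_t$ and
\begin{equation}\label{mp}
f(v_t)-\int_0^t\cL f(v_s)\,ds\quad\text{is a martingale for all }f\in C_c^\infty(\IR^3\setminus\{0\}).
\end{equation}
Its phase space density solves the linear Landau equation
\begin{equation}\label{landau}
\partial_tf+v\cdot\nabla_xf=\nabla_v\cdot(\sD\nabla_vf).
\end{equation}

\subsection{Uniqueness}\label{s:uniq}
The matrix $\sD$ has a smooth square root and the speed is conserved, so the martingale problem is well posed. The velocity is a Brownian motion on a sphere.

The path $x_t$ almost surely has no double points. Indeed, for a given speed the operator $v\cdot\nabla_x+\cL$ on $\IR^3\times S^2$ satisfies H\"ormander's condition, so the transition density is smooth for positive times \cite{Ho}. Hence $\IP(|x_t-x_s|\le r)\le Cr^3$, uniformly for $t-s$ in a compact subset of $(0,\infty)$. Since the path is Lipschitz, it suffices to sum this bound over a grid of $O(r^{-2})$ pairs of times and let $r\to0$.

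\subsection{Main assumptions and theorem}

\begin{assumption}
The positions of the charges form a Poisson process of intensity $\mu$ in $\IR^3$. Their values are independent marks with a fixed law on a finite subset of $\IR\setminus\{0\}$, and $\langle q^2\rangle=1$.
\end{assumption}

This includes equal repulsive charges, equal attracting masses and neutral mixtures.

\begin{assumption}
The initial state $z_0$ is independent of $\omega$ and has a probability density $f_0\in L^1(\IR^6)$ which does not depend on $\ep$.
\end{assumption}

\begin{theorem}\label{thm}
Let Assumptions 1 and 2 hold and let $T<\infty$. As $\ep\to0$, the probability that the solution of \eqref{newton} exists on $[0,T]$ tends to one, and its law converges weakly in $C([0,T];\IR^6)$ to that of the Landau diffusion with initial density $f_0$. In particular the averaged phase space density converges weakly to the solution of \eqref{landau}.
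\end{theorem}

Thus the scales above the interparticle distance contribute in full. A cutoff at that distance would give $2\pi/3$ in place of $2\pi$. The theorem concerns fixed scatterers and the law averaged over them. It does not treat a moving background or dynamical screening.

The linear Boltzmann equation was derived for scatterers of finite range in \cite{Ga,Sp,BBS}. The linear Landau equation was derived for smooth mixing force fields in \cite{KP,KR}, and for soft scatterers of finite range in \cite{DGL,DR,Ki}. Inverse power potentials were treated in \cite{DP} after an $\ep$-dependent truncation. Ayi \cite{Ay} treated a tagged particle in a gas with a potential of infinite range and extremely fast decay. The closest work is that of Nota, Simonella and Vel\'azquez \cite{NSV}. They constructed the force field of long range scatterers, estimated the deflections along straight lines, and on that basis predicted the Landau limit on the present time scale in the Coulomb case. Theorem~\ref{thm} proves this prediction. To our knowledge it is the first derivation of a collisional kinetic equation from Newton's equations with the untruncated Coulomb force.

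Besides the method of \cite{FS}, the proof borrows from \cite{KP} the device of stopping the path before it turns sharply or returns near its past. The replacement of distant charges by finitely many moments is the idea of the fast multipole method \cite{GR}. The compensation of a perturbation by a change of the underlying random variables is familiar from the Malliavin calculus.

\section{Proof of Theorem 1}

By approximation in $L^1$ we may assume that $f_0$ is bounded and compactly supported, with $0<v_-\le|v|\le v_+$ on its support. Let $D$ be a ball containing the unit neighborhood of all points that can be reached in time $T+1$ at speed $2v_+$. We write $A\les B$ if $A\le CB$ with $C$ independent of $\ep$ and of the scale considered. An event is \emph{overwhelming} if its complement has probability $O(\ep^j)$ for all $j$. The variables that we integrate have second moments bounded by a power of $1/\ep$, so such complements can be ignored. We often use the Mecke formula \cite{LP}
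\[
\IE\sum_cg(c,q_c,\omega)=\mu\Big\langle\int\IE\,g(c,q,\omega+q\delta_c)\,dc\Big\rangle .
\]
Fix $\beta=10^{-3}$, $\delta=10^{-5}$, $M=10^4$, and the following lengths, in increasing order:
\begin{gather*}
b=\ep\lambda^{1/3},\qquad \rho=\ep^{5/6-\beta/4},\qquad a=\ep^{2/3+\beta},\\
R_0=\ep^{2/3-\delta},\qquad R_1=\ep^{2/3-2\delta},\qquad h_0=\ep^{2/3-3\delta}.
\end{gather*}

\subsection{Decomposition of the force}
Let $\phi\in C_c^\infty(B(0,1))$ be radial, with integral one and with vanishing moments of orders $1,\dots,2M+1$. Put $\phi_L=L^{-3}\phi(\cdot/L)$ and, for $L\in\{b,2b,4b,\dots\}$,
\[
K^b=K*\phi_b,\qquad K_L=K*(\phi_L-\phi_{2L})=\ep L^{-2}k(\cdot/L),\qquad F_L=K_L*\tilde\omega .
\]
By the mean value property, $K^b=K$ outside $B(0,b)$ and $k$ is supported in $B(0,2)$. Also $|\nabla^jK^b(x)|\les\ep(b+|x|)^{-2-j}$. By the Paley--Wiener theorem $k=\Delta^M\tilde k$ with $\tilde k\in C_c^\infty(B(0,2))$. In particular $F_L=K_L*\omega$.

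Let $W$ be an independent centered Gaussian function on a large torus containing $D$, with Cameron--Martin space $H^{10}$. It is almost surely $C^5$. Let $\eta=\ep^{n_0}$, where $n_0\ge1$ is fixed and will be chosen in Section~\ref{s:remove}. \emph{Until that section, $z_t$ denotes the motion under the force}
\[
F=K^b*\tilde\omega-\eta\nabla W=\sum_{L\le\lambda^{-1/2}}F_L+F_{\rm rest}.
\]
A scale $L$ is \emph{inner} if $L\le a$ and \emph{outer} if $a<L\le\lambda^{-1/2}$. Together there are $(1+o(1))\lambda/\log2$ such scales. Their \emph{lags} are
\[
h_L=h_0\quad(\text{inner}),\qquad h_L=L^{1-2\beta}>h_0\quad(\text{outer}).
\]

Put $k_0(x)=x/|x|^3$ and $\sC(x)=\int k(y)\otimes k_0(y-x)\,dy$. The Fourier transform of $\sC$ is $16\pi^2|\xi|^{-4}\xi\otimes\xi\,(\hat\phi(\xi)-\hat\phi(2\xi))$. Thus $\sC$ is smooth and supported in $B(0,2)$. Integrating over the plane $\xi\cdot v=0$ and using Frullani's integral, we get $\int_0^\infty\sC(\sigma v)\,d\sigma=(\log2)\sD(v)$. Therefore, with summation over $i$ and $j$,
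\begin{equation}\label{kubo}
\int_0^\infty\big[\partial_i\psi_j(v)\,\sC_{ji}(\sigma v)+\sigma\,\psi_j(v)\,\partial_i\sC_{ji}(\sigma v)\big]d\sigma=(\log2)\,\cM\psi(v).
\end{equation}

Let $\chi$ be smooth, equal to one on $B(0,1)$ and supported in $B(0,2)$, and let $C_0=4v_+$.

\begin{lemma}\label{l:bounds}
For all $L$ and $j$,
\begin{equation}\label{static}
\IE|\nabla^jF_L(x)|^2\les\lambda^{-1}L^{-1-2j},\quad \IE|F_L(x)|\les L/\ep,\quad \IE|F_{\rm rest}(x)|^2\les\lambda^{-1/2}.
\end{equation}
On an overwhelming event $\Omega_0$ the following hold in $D$, for $j\le3$.
\begin{enumerate}
\item[(i)] Every ball of radius $\lambda h_0$ contains at most $\ep^{-10\delta}$ charges, and every ball of radius $R_0$ contains at least one.
\item[(ii)] For outer $L$ we have $|\nabla^jF_L|\le L^{-1/2-j-3\beta}$. Moreover, for every lag $h$ and all $x,y$,
\[
\Big|\int\chi\Big(\frac{c-x}{C_0h}\Big)\nabla^jK_L(y-c)\,\tilde\omega(dc)\Big|\le L^{-2-j}h^{3/2-3\beta}.
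\]
\item[(iii)] $|\nabla^jF_{\rm rest}|+\|W\|_{C^5}\le\ep^{-\delta}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The bounds \eqref{static} follow from the formulas for the first two moments of a Poisson integral, and (i) from the tails of the Poisson law. By Bernstein's inequality, a centered Poisson integral with variance $V$ and jumps at most $J$ exceeds $t$ with probability at most $\exp(-c\min(t^2/V,t/J))$. For the integral in (ii), $V\les\lambda^{-1}L^{-4-2j}h^3$ and $J\les\ep L^{-2-j}$. Hence $t^2/V\gtrsim\lambda^{1+2\beta}$ and $t/J\gtrsim a^{3/2-3\beta}/\ep\ge\ep^{-\beta/2}$. The same holds for $F_L$ with $h$ replaced by $L$. A net of polynomial size gives (ii). For (iii), every moment of every derivative of the Poisson part of $F_{\rm rest}$ is bounded by a power of $\lambda$, and we apply the Sobolev and Markov inequalities.
\end{proof}

We call a curve \emph{monotone} if its velocity stays within $|v|/10$ of a fixed vector $v$ with $v_-/2\le|v|\le2v_+$.

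\begin{corollary}\label{c:tube}
Let $F'$ be the force $F$ with at most two charges deleted. Let $y(r)$ be a monotone curve of duration at most $h_0$ which stays at distance at least $\rho$ from the remaining charges. Put $g_j(r)=\sup_{B(y(r),\rho/2)}|\nabla^jF'|$. Then on $\Omega_0$
\begin{equation}\label{tube}
h_0\int\big(g_0/\rho+g_1\big)\,dr\les\ep^{\beta/3}.
\end{equation}
In particular $\int g_0\,dr\les\ep^{1/6}$.
\end{corollary}

\begin{proof}
The inner scales involve at most $\ep^{-10\delta}$ charges. They contribute $O(\ep^{-10\delta}h_0\ep/\rho^2)=O(\ep^{\beta/2-13\delta})$. The $j$th derivative of the rest of $F'$ is $O(a^{-1/2-j-3\beta})$, and this contributes $O(\ep^{0.1})$.
\end{proof}

\subsection{A substitute for mixing}
Let $B=B(c_0,R)$ with $R_0\le R\le1$, and let $r\gtrsim\ep^{-\delta}R$. A \emph{reservoir} in $B$ consists of the charges in $B$ with one given value $q$, or of half of them selected by independent coin tosses. Its mean size is $N\asymp\mu R^3\ge\ep^{-2\delta}$. Fix an integer $p$, large in terms of $n_0$. The \emph{moments} of the reservoir are
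\[
m=\sum_cm(c),\qquad m(c)=\big(((c-c_0)/R)^\alpha\big)_{|\alpha|\le p}.
\]
We write $m=(m_0,m')$, where $m_0$ is an integer, and we let $dm$ be the product of counting and Lebesgue measure. The \emph{multipole} with moments $m$ is the potential
\begin{equation}\label{multipole}
q\sum_{|\alpha|\le p}\frac{m_\alpha R^{|\alpha|}}{\alpha!}\,\partial_c^\alpha G(x-c)\big|_{c=c_0},
\end{equation}
smoothly cut off inside $B(c_0,r)$.

\begin{lemma}\label{l:multi}
{\rm(i)} If $g$ is independent of $W$ and $\|g\|_{C^{10}}\le\eta\ep^{10}$, then adding $g$ to the potential changes the conditional law of $F|_D$, given $\omega$ and $g$, by $O(\ep^{10})$ in total variation. The same bound holds for the force in $D\setminus B(c_0,r)$ when a reservoir of size $O(N)$ is replaced by its multipole.

{\rm(ii)} On the overwhelming event $N/2\le m_0\le2N$, the vector $m$ has a density $\varpi$. For shifts $u=(u_0,u')$ with $u_0\in\{0,1\}$ and $|u'|\le\sqrt N$, and for each fixed $j$,
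\[
\int\sup_u|\nabla_{u'}^j\varpi(m-u)|\,dm\les N^{-j/2},\qquad
\int|\varpi(m-u)-\varpi(m)|\,dm\les\frac{1+|u|}{\sqrt N}.
\]
\end{lemma}

\begin{proof}
By the Cameron--Martin formula, the laws of $\eta W+g$ and $\eta W$ differ by $O(\|g\|_{H^{10}}/\eta)$ in total variation. Outside $B(c_0,r/2)$, the Taylor remainder in \eqref{multipole} and its first ten derivatives are $O(\ep^{\delta p-C})$ with an absolute constant $C$. Multiplying it by a cutoff and taking $p$ large gives (i).

For $c$ uniform in $B$, the vector $m'(c)$ is bounded, has a nondegenerate covariance, and has a law which does not depend on $\ep$. Its characteristic function has modulus less than one for $\xi\neq0$. It is $O(|\xi|^{-1/p})$ by the van der Corput estimate for polynomial phases \cite{SW}. It follows that, for $n$ large, the characteristic function of the standardized sum of $n$ copies, together with any fixed number of its derivatives, is bounded uniformly in $n$ by any prescribed negative power of $1+|\xi|$. Let $\nu=\dim m'$. By Fourier inversion the density $\varpi_n$ of the sum satisfies
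\[
|\nabla^j\varpi_n(m')|\les n^{-(j+\nu)/2}\big(1+n^{-1/2}|m'-n\IE m'(c)|\big)^{-\nu-1}.
\]
This gives the first bound in (ii), and the second when $u_0=0$. When $u_0=1$, it allows us to replace $u$ by $m(c)$ with $c$ uniform. It remains to note that a Poisson law of mean $N$ and its translate by one differ by $O(N^{-1/2})$ in total variation.
\end{proof}

\begin{lemma}\label{l:mix}
Let $L$ be outer and $r\asymp h_L$. Let $\Lambda$ be a measurable function of the force and the charges outside $B(y,r)$, where the force is used only in $D$, and suppose $|\Lambda|\le1$. Let $F'=K'*\tilde\omega$ with $K'$ bounded and compactly supported. Then $|\IE[\Lambda F_L(y)]|\les\ep^{0.4}$. Moreover, for $j=0,1$ and all $y'$,
\begin{multline*}
\big|\IE[\Lambda\,\nabla^jF_L(y)\otimes F'(y')]-\IE\Lambda\;\IE[\nabla^jF_L(y)\otimes F'(y')]\big|\\
\les\ep^{0.4}L^{1-j}\big(\IE|F'(y')|^2\big)^{1/2}
+\ep^\delta\mu\int|\nabla^jK_L(y-c)|\,|K'(y'-c)|\,dc .
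\end{multline*}
\end{lemma}

\begin{proof}
Put $R=L^{1-1.8\beta}$ if $L\le\ep^{0.1}$, and $R=\ep^{0.11}$ otherwise. In both cases $R_0\le R\les\ep^\delta r$. Fix $q$, a point $c_0\in B(y,3L)$ and a reservoir in $B=B(c_0,R)$. Let $Y$ be an integrable function of the charges not in the reservoir, and put
\[
J(c)=\IE[Y(\omega)\Lambda(\omega+q\delta_c)].
\]
By Lemma~\ref{l:multi}(i), for $c\in B$,
\[
J(c)=\hat J(m(c))+O(\ep^{10}\IE|Y|),\qquad \hat J(u)=\int\tilde\Lambda(m)\,\varpi(m-u)\,dm .
\]
Here $\tilde\Lambda(m)$ is the expectation of $Y\Lambda$ with the reservoir replaced by the multipole with moments $m$. By Lemma~\ref{l:multi}(ii), the function $\tilde J(c)=\hat J(m(c))$ satisfies
\begin{equation}\label{J1}
|\nabla^j\tilde J|\les R^{-j}\IE|Y|,\qquad |\tilde J-\IE[Y\Lambda]|\les\ep^\delta\IE|Y| .
\end{equation}
The Taylor polynomials of a harmonic function are harmonic. Hence the multipole with moments $\Delta_cm(c)$ is zero, and $\hat J$ is constant in that direction. Only the second derivatives of $\hat J$ therefore contribute to $\Delta\tilde J$, and
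\begin{equation}\label{J2}
|\Delta\tilde J|\les N^{-1}R^{-2}\IE|Y| .
\end{equation}
We claim that
\begin{equation}\label{J3}
\Big|\mu\int\nabla^jK_L(y-c)J(c)\,dc\Big|\les\ep^{0.4}L^{1-j}\IE|Y| .
\end{equation}
If $L\le\ep^{0.1}$, take $c_0=y$ and use $k=\Delta^M\tilde k$. The left side is then at most $C\mu\ep L^{1-j}((L/R)^{2M}+\ep^{10})\IE|Y|$, which suffices. If $L>\ep^{0.1}$, mollify $J$ on the scale $\ep^3$. By \eqref{J1} and \eqref{J2}, used around every $c_0$, this changes $J$ by $O(\ep^3R^{-1}\IE|Y|)$. The result has Laplacian $O((N^{-1}R^{-2}+\ep^4)\IE|Y|)$. Moving one Laplacian from $K_L$ gives the leading term $\ep L^{3-j}R^{-5}\IE|Y|$, and \eqref{J3} follows.

The Mecke formula and \eqref{J3} with $Y=1$ give the first assertion. For the second, split the charges into two halves by coin tosses, and write $F'=F'_1+F'_2$ accordingly. By the Mecke formula the first expectation equals
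\[
\mu\Big\langle q\int\nabla^jK_L(y-c)\otimes\IE\big[\Lambda(\omega+q\delta_c)\big(F_1'(y')+F_2'(y')+qK'(y'-c)\big)\big]dc\Big\rangle .
\]
For $F_1'$ we use \eqref{J3} with reservoirs taken from the second half, and vice versa. For the last term we use \eqref{J1} with $Y=1$.
\end{proof}

\subsection{Stopping and the main estimate}
Fix $\theta_0,\theta_1>0$. Let $\tau$ be the first time $t\le T$ at which one of the following occurs, with $\tau=T$ if there is none:
\begin{equation}\label{stop}
\begin{gathered}
|v_t|\notin(v_-/2,2v_+);\qquad |v_t-v_s|\ge v_-/100\ \text{ for some }s\in[t-\theta_0,t];\\
|x_t-x_s|\le\theta_1\ \text{ for some }s\le t-\theta_0 .
\end{gathered}
\end{equation}
Before $\tau$ the state lies in a fixed compact set $\mathcal K$, and the path is monotone on intervals of length $\theta_0$. It spends a total time $O(r)$ in any ball of small radius $r$.

The flow preserves Lebesgue measure. So for any functional $g$ of the path and the medium,
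\begin{equation}\label{liouville}
\IE[\one_{s<\tau}\,g]=\int_{\mathcal K}\IE[\Lambda_{s,z}\,g]\,dz,\qquad
\Lambda_{s,z}=f_0(z_0)\one_{s<\tau}\le\|f_0\|_\infty .
\end{equation}
On the right, everything is evaluated on the trajectory with $z_s=z=(x,v)$. If $s<\tau$, its past avoids the half ball
\[
H_z=\{y:\ (y-x)\cdot v>0,\ |y-x|<\theta_1\}.
\]
Consequently $\Lambda_{s,z}$, multiplied by any function of the past, depends only on the force in $D\setminus H_z$.

A \emph{block} is an interval of length $h_0$ contained in $[0,\tau]$. Put $\pi_0=\mu h_0\rho^2\le\ep^{1/3-\beta/2-3\delta}$.

\begin{lemma}\label{l:enc}
Let $b\le d\le2a$. The following hold, and they also hold for $\eta=0$.
\begin{enumerate}
\item[(i)] The expected number of charges approached within $d$ during some block is $O(\mu d^2)$.
\item[(ii)] The expected number of charges approached within $d$ during a block in which another charge is approached within $2\rho$ is $O(\mu d^2\pi_0)$.
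\item[(iii)] With probability $1-O(\ep^{0.1})$, we have $\tau\ge h_0$ and at most two charges are approached within $2\rho$ during any block.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a charge $c$ and a block. Let $t_*$ be the time of closest approach in the block, and let $d_*=\max(b,|x_{t_*}-c|)$. Call $t'$ an anchor if it lies in the block and $|t'-t_*|\le d_*$. Then $|x_{t'}-c|\les d_*$. By monotonicity, $b+|x_t-c|\gtrsim d_*+|t-t'|$ throughout the block.

Let $y(t)$, $|t-t'|\le h_0$, be the orbit with data $z_{t'}$ under the force $q_cK^b(\cdot-c)$ alone. It has length $O(h_0)$. Follow the path from $t'$ in either direction within the block, until it comes within $2\rho$ of another charge. As long as $w=x-y$ is small compared with $d_*+|t-t'|$, we have
\[
|\ddot w|\le g_0+C\ep(d_*+|t-t'|)^{-3}|w| .
\]
Since $\ep/d_*\le\lambda^{-1/3}$, a continuity argument gives $|\dot w|\le2\int g_0$. Hence $|w|\le\rho$ by \eqref{tube}. So in case (ii), for every anchor, another charge lies within $3\rho$ of the orbit $y$. Call this event $A_1$. For given $(z_{t'},c)$ it has Poisson probability $O(\pi_0)$.

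If three charges are approached within $2\rho$, let $c$ be the middle one in the order of closest approach. We apply the same argument in both directions. For every anchor, either another charge lies within $C\rho$ of $c$, or two distinct other charges lie within $3\rho$ of $y$. This event $A_2$ has probability $O(\mu\rho^3+\pi_0^2)$.

Let $A_0$ be the sure event. In each of the three cases, the number of charges with $d'\le d_*<2d'$ is at most
\[
\frac1{d'}\int_0^\tau\sum_c\one_{|x_t-c|\le Cd'}\,\one_{A_j}\,dt .
\]
By \eqref{liouville} and the Mecke formula this has mean $O(\mu d'^2\sup\IP(A_j))$. We sum over dyadic $d'$, and note that $\mu\rho^2(\mu\rho^3+\pi_0^2)\les\ep^{0.1}$. Finally, with probability $1-O(\pi_0)$ no charge lies within $3\rho$ of the initial free flight of duration $h_0$. Then $\tau\ge h_0$ by \eqref{tube}.
\end{proof}

An \emph{$L$-weight} is a jointly measurable family of random vector fields $\psi_s(v)$ on $|v|\le3v_+$ with two properties. Its $C^2$-norm is at most one, and $\psi_s$ is a function of the path up to time $s$ and of the charges outside $B(x_s,C_0h_L)$. Define
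\begin{equation}\label{eL}
e_L=\sup_\psi\Big|\int_0^T\IE\Big[\one_{s+h_L<\tau}\,\psi_s(v_{s+h_L})\cdot F_L(x_{s+h_L})-\one_{s<\tau}\frac{\log2}{\lambda}\cM\psi_s(v_s)\Big]ds\Big| .
\end{equation}

\begin{proposition}\label{p:main}
For all fixed $\theta_0,\theta_1$ and $n_0$, the sum of $e_L$ over the inner and outer scales tends to zero.
\end{proposition}

The proof is given in Sections~\ref{s:inner} and~\ref{s:outer}. We first draw the consequences.

\subsection{Tightness}
Let $\IE_t$ denote conditional expectation given the path up to time $t$. For smooth $f$, put $Z_L(t)=\one_{t<\tau}\nabla f(v_t)\cdot F_L(x_t)$, and define the corrector
\[
f_1(t)=\sum_{L\le\lambda^{-1/2}}\int_t^{t+h_L}\IE_tZ_L(r)\,dr .
\]
By the tower property,
\begin{equation}\label{ptf}
f(v_{t\wedge\tau})+f_1(t)-\int_0^t\Big[\sum_L\IE_sZ_L(s+h_L)+\one_{s<\tau}\nabla f(v_s)\cdot F_{\rm rest}(x_s)\Big]ds
\end{equation}
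is a martingale. In \eqref{eL}, take $\psi_s$ to be a multiple of $\nabla f$ with a suitable adapted sign. Proposition~\ref{p:main}, \eqref{static} and \eqref{liouville} then show that the integrand in \eqref{ptf} differs from $\one_{s<\tau}\cL f(v_s)$ by $o(1)$ in $L^1(ds\times\IP)$.

Next, $|f_1(t)|\les\IE_t\Xi$, where
\[
\Xi=\sum_L\sup_t\int_t^{t+h_L}\one_{r<\tau}|F_L(x_r)|\,dr .
\]
On $\Omega_0$ the outer scales contribute at most $\sum L^{1/2-5\beta}=o(1)$. A single charge contributes $O(\ep/L)$ to the inner scale $L$. So the inner scales contribute $O(\ep^{-10\delta})$ on $\Omega_0$, and $O(\ep/b+\ep^{1-10\delta}/\rho)$ on the event of Lemma~\ref{l:enc}(iii). Thus $\IE\Xi\to0$, and $f_1\to0$ in $L^1$, uniformly over stopping times.

Let $\hat z$ equal $z$ up to time $\tau$, and let it continue afterwards as a Landau diffusion driven by an independent Brownian motion. We have shown that $f(\hat v_t)-\int_0^t\cL f(\hat v_s)\,ds$ is a martingale up to an error which is $o(1)$ in $L^1$, uniformly over stopping times. Taking $f=v_i$ and $f=|v|^2$, we obtain
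\[
\IE|\hat v_{\sigma'}-\hat v_\sigma|^2\le Cr+o(1)
\]
for stopping times $\sigma\le\sigma'\le(\sigma+r)\wedge T$. The velocities are bounded, so Aldous's criterion \cite{Al} gives tightness. The paths are continuous, so tightness holds in $C([0,T];\IR^6)$.

\subsection{Identification of the limit}
Every limit of $\hat z$ solves \eqref{mp}, and so $\hat z$ converges to the Landau diffusion. The paths for which \eqref{stop} occurs in $[0,T]$ form a closed set. By Section~\ref{s:uniq}, its probability under the Landau diffusion is arbitrarily small if first $\theta_0$ and then $\theta_1$ are chosen small. Since $z=\hat z$ up to time $\tau$, we obtain the following.

\begin{proposition}\label{p:noisy}
For every $n_0$, the motion under $F$ converges in law to the Landau diffusion. For every $\kappa>0$ there are $\theta_0,\theta_1$, independent of $n_0$, such that $\limsup_{\ep\to0}\IP(\tau<T)\le\kappa$.
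\end{proposition}

\subsection{The inner scales}\label{s:inner}
We prove that, uniformly in inner $L$,
\begin{equation}\label{inner}
e_L\les\frac\ep L+\ep^{\beta/3}+\frac{\one_{L<\lambda b}+o(1)}{\lambda}.
\end{equation}
The sum of these bounds tends to zero. Write $h=h_0$, $t=s+h$ and $z_s=(x,v)$.

\medskip\noindent\emph{Step 1: isolation of one charge.}
For a charge $c$, let $E$ be the event that no other charge lies within $\rho$ of the segment $x+[0,h]v$. Let $\Gamma\subset E$ be the event that, in addition, $|x_{s+r}-x-rv|\le\rho/2$ for $0\le r\le h$. Along a monotone curve $\int|K^b|\les\ep/b$. So by \eqref{tube} and a continuity argument, on $\Gamma\cap\Omega_0$ the velocity stays within $O(\lambda^{-1/3})$ of $v$.

In each term of $F_L(x_t)=\sum_cq_cK_L(x_t-c)$ we replace $\one_{t<\tau}$ by $\one_{s<\tau}\one_\Gamma$. We claim that this changes \eqref{eL} by $O(\ep/L+\ep^{\beta/3})$.

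First let $t<\tau$ and $|x_t-c|\le2L$. Discard the charges counted in Lemma~\ref{l:enc}(ii) with $d=2L$. If $L\ep^{1/6}\ge b$, discard also those counted in (i) with $d=L\ep^{1/6}$. The cost is
\[
O\big((\ep/L)\,\mu L^2(\pi_0+\ep^{1/3})\big)=O(\ep^{\beta/3}).
\]
For a remaining $c$, the other charges deflect the path from the segment by $o(\rho)$. The charge $c$ deflects it by $O(\ep\lambda+L\ep/(L\ep^{1/6}))=o(\rho)$. Hence $\Gamma$ holds.

Next consider the times $\tau\le t<\tau+h$. If $L\ge\rho/8$, they contribute $O(h\ep^{1-10\delta}L^{-2})=O(\ep^{\beta/3})$. If $L<\rho/8$, take any such time with a nonzero term. By $\Gamma$, the path from $\tau$ up to that time is monotone and comes within $2L$ of only one charge. The contribution is therefore $O(\ep/L)$. This proves the claim.

By \eqref{liouville} and the Mecke formula, it remains to evaluate
\begin{equation}\label{I}
I=\mu q\int_{|c-c_0|\le4a}\IE\big[\Lambda_{s,z}\one_\Gamma\,\psi_s(v_t)\cdot K_L(x_t-c)\big]\,dc,\qquad c_0=x+hv,
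\end{equation}
for fixed $s,z,q$. Here the configuration is $\omega+q\delta_c$.

\medskip\noindent\emph{Step 2: screening the charge from the past.}
Use coordinates in which $v$ lies along the first axis. On polynomials $P$ of degree at most $p$, the functionals $\nabla P(y)$, with $y$ in any open set, span the annihilator of the constants. We can therefore fix finitely many distinct points $\hat y_0,\hat y_1,\dots$, at distance at least one from the axis, and vector valued polynomials $d_i$, such that
\[
P(y)=P(\hat y_0)+\sum_id_i(y)\cdot\nabla P(\hat y_i).
\]
Take as reservoirs the charges of value $q$ in the balls $B(c_0+R_1\hat y_i,R_0)$. They lie in $B(x,C_0h)$. Their distance from the complement of $H_z$, and from the tube in the definition of $E$, is $\gtrsim R_1$. By Lemma~\ref{l:multi} we may replace them in \eqref{I} by multipoles. From now on $m$ denotes the moments of all these reservoirs, and $\varpi$ the product density.

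The polynomial identity provides a shift $u(c)$ of $m$, made of one unit charge and finitely many dipoles, which has the same moments up to order $p$ as the charge at $c$. It satisfies $|\nabla^ju|\les\ep^{-\delta}R_1^{-j}$, and $\ep^{-\delta}=o(\sqrt N)$. We take $m+u(c)$ as the new variable $m$. Its density is $\varpi_c=\varpi(\cdot-u(c))$. By Lemma~\ref{l:multi}(ii) and $a=o(R_1)$,
\begin{equation}\label{env}
\int\sup_c|\nabla_c^j\varpi_c|\,dm\les R_1^{-j},\qquad \int\sup_c|\varpi_c-\varpi|\,dm=o(1).
\end{equation}
The force is now the sum of two parts. The first, $F^0$, comes from the multipoles $m$, the other charges, the background and $W$. It does not depend on $c$. The second is the force of the charge at $c$ minus that of the multipoles $u(c)$. Outside $B(c_0,h|v|/4)$ its potential is $O(\ep^{\delta p-C})$ in $C^{10}$. By Lemma~\ref{l:multi}(i) we may cut it off so that it vanishes outside $H_z$. All these changes cost $O(\ep^6)$ in \eqref{I}. \emph{After them, $\Lambda_{s,z}\psi_s$ does not depend on $c$.}

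In the tube the force is $F^0+qK^b(\cdot-c)+P_c$, where
\begin{equation}\label{cloud}
|P_c|\les\ep R_1^{-2},\qquad |\nabla_xP_c|+|\nabla_cP_c|\les\ep R_1^{-3}.
\end{equation}
The removed charges and the multipoles contribute $O(\ep^{1-3\delta}R_1^{-2-j})$ to the $j$th derivative of the force in the tube. So on $E\cap\Omega_0$ the force $F^0$ satisfies \eqref{tube} along the segment. We fix such an $F^0$.

\medskip\noindent\emph{Step 3: the response to the screened charge.}
Let $x^0(r)$, $0\le r\le h$, be the motion from $(x,v)$ under $F^0$. It stays within $o(\rho)$ of $x+rv$, and $|\dot x^0-v|\les\ep^{1/6}$. Let $x^c(r)$ be the motion under the whole force, except that $F^0$ and $P_c$ are evaluated at the nearest point of the closed ball $B(x+rv,\rho/2)$. The event $\Gamma$ holds exactly when $x^c$ stays in these balls, and then $x^c$ is the true path. In all cases $|\dot x^c-v|\les\lambda^{-1/3}$. Put $w=x^c-x^0$.

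For a time $r$, let $\ell\ge\max(b,|x^c(r)-c|)$ and $d=\max(b,\min_{[0,r]}|x^c-c|)$. The term $F^0(x^c)-F^0(x^0)$ is at most $g_1|w|$, and $h\int g_1\les\ep^{\beta/3}$. Hence
\begin{equation}\label{w0}
\sup_{[0,r]}|w|\les\int_0^r\sigma\big(|K^b(x^c(r-\sigma)-c)|+\ep R_1^{-2}\big)d\sigma\les\ep^{1-2\delta}+\ep\ell/d .
\end{equation}
As $\ep/d\le\lambda^{-1/3}$, this implies $|x^c(h)-c|\les a$. Now let $h-r\les a$ and $\ell\les a$, and put $\Delta_0=\int_0^h\sigma P_{c_0}(c_0-\sigma v)\,d\sigma=O(\ep^{1-2\delta})$. By \eqref{cloud} and \eqref{w0},
\begin{equation}\label{w1}
\begin{aligned}
w(r)&=\Delta_0+q\int_0^r\sigma K^b(x^c(r-\sigma)-c)\,d\sigma+O(\ep^{\beta/4}\ep\ell/d),\\
\dot w(r)&=q\int_0^rK^b(x^c(r-\sigma)-c)\,d\sigma+O(\ep^{\beta/4}\ep/d).
\end{aligned}
\end{equation}
At time $r-\sigma$ the velocity differs from $v$ by $O(\ep/d+\ep^{1/6})$. If $\sigma\ge C\ell$, it differs by $O(\ep/\sigma+\ep^{1/6})$. Thus
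\begin{equation}\label{line}
|x^c(r-\sigma)-x^c(r)+\sigma v|\les\ep\ell/d+\ep\log(2+\sigma/\ell)+\ep^{1/6}\sigma .
\end{equation}
In the first line of \eqref{w1}, the range $\sigma\le C\ell$ gives $O(\ep\ell/d)$. In the remaining range, \eqref{line} allows us to replace the kernel by $K(-\sigma v)$ with total error $O(\ep)$. Therefore
\begin{equation}\label{w2}
|w(r)-\Delta(\ell)|+\ell|\dot w(r)|\les\frac{\ep\ell}d,\qquad \Delta(\ell)=\Delta_0-q\ep\frac v{|v|^3}\log\frac h\ell .
\end{equation}

Put $\bar x=x^0(h)+\Delta(L)$, which does not depend on $c$. Applying \eqref{w2} with $r=h$ and $\ell=\max(L,|x^c(h)-c|)$, we find $|x^c(h)-\bar x|=o(\ell)$. So both $K_L(x^c(h)-c)$ and $K_L(\bar x-c)$ vanish unless
\[
\xi=(\bar x-c)/L\in B(0,3),
\]
and in that case $|x^c(h)-c|\le4L$. From now on $d=d(\xi)$ refers to $r=h$. Define
\[
X_\ep(\xi)=\frac{x^c(h)-\bar x}\ep,\qquad V_\ep(\xi)=\frac{L\dot w(h)}\ep .
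\]
By \eqref{w2}, $|X_\ep|+|V_\ep|\les L/d$.

Suppose that $d'\le d<2d'$. Apply \eqref{w2} at the time of closest approach, which lies in $[h-CL,h]$, with $\ell=2d'$. It shows that $c$ is within $Cd'$ of the curve $x^0([h-CL,h])+\Delta(2d')$, which does not depend on $c$. Hence
\begin{equation}\label{weakL2}
|\{\xi\in B(0,3):\ d(\xi)\le\varkappa L\}|\les\varkappa^2\qquad\text{for all }\varkappa>0 .
\end{equation}
In particular $X_\ep$ and $V_\ep$ are bounded in $L^{3/2}(B(0,3))$.

Now let $L\ge\lambda b$, and let $\xi$ stay at a fixed positive distance from the ray $\IR_+v$. By \eqref{line} we have $d\gtrsim L$. Then \eqref{w1} and \eqref{line} give $V_\ep=qV+o(1)$ and $X_\ep=qX+o(1)$ uniformly, where
\begin{align*}
V(\xi)&=\int_0^\infty k_0(\xi-\sigma v)\,d\sigma,\\
X(\xi)&=\lim_{S\to\infty}\Big[\int_0^S\sigma k_0(\xi-\sigma v)\,d\sigma+\frac v{|v|^3}\log S\Big].
\end{align*}
By the $L^{3/2}$ bound, the convergence also holds in $L^1(B(0,3))$.

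\medskip\noindent\emph{Step 4: evaluation.}
If $E$ holds and $\Gamma$ fails, then \eqref{w0} forces $d\les L\ep^{1/6}$. By \eqref{weakL2} and \eqref{env}, we may replace $\one_\Gamma$ by $\one_E$ in \eqref{I}, and the true path by $x^c$, at the cost $O(\mu\ep L\ep^{1/3})=O(\ep^\beta)$. Write $\psi=\psi_s$. Taylor's formula, with $\ep/d\le\lambda^{-1/3}$ and $\dot x^0(h)=v+o(1)$, gives
\begin{multline*}
\psi(\dot x^c(h))\cdot K_L(x^c(h)-c)=\psi(\dot x^0(h))\cdot K_L(\bar x-c)\\
+\frac{\ep^2}{L^3}\Big[\partial_i\psi_j(v)\,V_{\ep,i}\,k_j+\psi_j(v)\,X_{\ep,i}\,\partial_ik_j+o(L/d)\Big](\xi).
\end{multline*}
The first term is large, but it depends on $c$ only through $K_L=\ep L^{2M-2}\Delta^M[\tilde k(\cdot/L)]$. We integrate it against $\varpi_c$ and move the derivatives onto $\varpi_c$. By \eqref{env} it contributes $O(\mu\ep L(L/R_1)^{2M})=O(\ep)$.

Since $\mu\ep^2=1/\lambda$, the second term contributes $O(1/\lambda)$ for every inner $L$. If $L\ge\lambda b$, we may replace $X_\ep,V_\ep,\varpi_c,\one_E$ in it by $qX,qV,\varpi,1$, with error $o(1/\lambda)$. The $\xi$-integral is then the left side of \eqref{kubo}, because $\int\nabla k=0$. Restoring the reservoirs, we obtain
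\[
I=q^2\frac{\log2}\lambda\,\IE[\Lambda_{s,z}\cM\psi_s(v)]+o(1/\lambda).
\]
Averaging over $q$ and integrating over $z$ and $s$ proves \eqref{inner}.

\subsection{The outer scales}\label{s:outer}
Put $S_L=1+\sum_{L'<L}e_{L'}$. We prove that, for outer $L$,
\begin{equation}\label{outer}
e_L\les(L^{0.08}+\ep^\delta)S_L .
\end{equation}
The sum of the prefactors over the outer scales tends to zero. So \eqref{inner} and \eqref{outer} imply Proposition~\ref{p:main}.

Write $h=h_L$ and $h'=h_{L'}$, and let $\|\cdot\|_j$ be the norm of $L^j(ds\times\IP)$. Let $(\tilde x,\tilde v)$ be the motion in which the force is switched off at time $\tau$. By \eqref{liouville}, the bounds \eqref{static} hold along the path before $\tau$.

\medskip\noindent\emph{Step 1: velocity increments.}
Put $\Theta=\sup_{r\le h}\|\tilde v_{s+r}-\tilde v_s\|_2$. We show that
\begin{equation}\label{modulus}
\Theta^2\les S_LL^{1-5\beta}.
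\end{equation}
Start from
\[
|\tilde v_{s+r}-\tilde v_s|^2=2\int_0^r\one_{s+r'<\tau}(v_{s+r'}-v_s)\cdot F(x_{s+r'})\,dr',
\]
and split $F$ into scales. If $r'>h'$, then $L'<L$, and $v\mapsto v-v_s$ is a multiple of an $L'$-weight at time $s+r'-h'$. These terms contribute $O(hS_L)$ in total. The outer scales with $r'\le h'$, together with $F_{\rm rest}$, contribute at most
\[
C\Theta\Big(h+\sum_{L'}\min(h,h')L'^{-1/2}\Big)\les\Theta L^{1/2-2\beta}.
\]
The inner scales with $r'\le h_0$ contribute at most $C\|A_{\rm rest}+\sum A_{L'}\|_2^2$, where $A_{L'}=\int_s^{s+h_0}\one_{t<\tau}|F_{L'}(x_t)|\,dt$ and $A_{\rm rest}$ is defined likewise. For inner $L'$ we have $A_{L'}\les\ep^{1-10\delta}/L'$ on $\Omega_0$, and $\|A_{L'}\|_1\les h_0L'/\ep$. So $\|A_{L'}\|_2^2\les h_0\ep^{-10\delta}$. The other terms have total norm $O(h_0a^{-1/2})$. The contribution is thus $O(\ep^{2/3-2\beta})=O(L^{1-5\beta})$, and \eqref{modulus} follows.

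\medskip\noindent\emph{Step 2: expansion about the free flight.}
Write $(x,v)=z_s$, $y=x+hv$ and $\psi=\psi_s$. At the cost $O(h\sup|F_L|)=O(L^{1/2-5\beta})$, we replace the first term in \eqref{eL} by $\one_{s<\tau}\psi(\tilde v_{s+h})\cdot F_L(\tilde x_{s+h})$. By Taylor's formula this equals
\begin{equation}\label{taylor}
\one_{s<\tau}\,\psi(v)\cdot F_L(y)+\int_0^h\one_{s+r<\tau}\,Y_r\cdot F(x_{s+r})\,dr
\end{equation}
plus a remainder, where
\[
Y_{r,i}=\partial_i\psi_j(v)F_{L,j}(y)+(h-r)\psi_j(v)\,\partial_iF_{L,j}(y),\qquad |Y_r|\les L^{-1/2-5\beta}.
\]
The remainder has $L^1$-norm $O(L^{-1/2-3\beta}(h/L)^2\Theta^2)=O(S_LL^{1/2-12\beta})$.

Choose scales $L_1\asymp L^{1.2}$ and $L_2\asymp L^{0.8}$, and split $F$ in \eqref{taylor} at these scales. By \eqref{static}, the scales $L'\ge L_2$ and the field $W$ contribute $O(hL^{-1/2-5\beta}L_2^{-1/2})=O(L^{0.1-7\beta})$.

\medskip\noindent\emph{Step 3: the scales $L'<L_1$.}
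For both inner and outer $L'$, \eqref{static} gives
\[
h'\,\|\one_{s<\tau}F_{L'}(x_s)\|_1\les L'^{1/2-2\beta}.
\]
The range $r\le h'$ therefore contributes $O(L^{0.1-8\beta})$ in total.

For $r>h'$ put $s'=s+r-h'$. Write $Y_r=Y^{\rm in}+Y^{\rm out}$, where $Y^{\rm in}$ is obtained by inserting the factor $\chi((c-x_{s'})/(C_0h'))$ in the integral $F_L=K_L*\tilde\omega$ and in its gradient. By Lemma~\ref{l:bounds}(ii), $|Y^{\rm in}|\les L^{-2-2\beta}h'^{3/2-3\beta}$. Since $h'\le h$, the total contribution of $Y^{\rm in}$ is at most
\[
ChL^{-2-2\beta}h^{1/2-3\beta}\sum_{L'<L_1}L'^{1/2-2\beta}\les L^{0.1-11\beta}.
\]
If $s'<\tau$, then $B(x_{s'},C_0h')\subset B(x_s,C_0h)$, because $s'-s\le h-h'$. So $\one_{s'<\tau}Y^{\rm out}$ is a function of the path up to time $s'$ and of the charges outside $B(x_{s'},C_0h')$. On $\Omega_0$ it is $O(L^{-1/2-8\beta})$. After truncation at this level, it is a multiple of an $L'$-weight which is constant in $v$. By the definition of $e_{L'}$, its total contribution is
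\[
O\Big(hL^{-1/2-8\beta}\sum_{L'<L_1}(e_{L'}+1/\lambda)\Big)=O(S_LL^{1/2-10\beta}).
\]

\medskip\noindent\emph{Step 4: the scales $L_1\le L'<L_2$.}
Let $F'$ be the sum of these $F_{L'}$. Its kernel is $K'=K*(\phi_{L_1}-\phi_{L_2})$, and $|K'(x)|\les\ep/|x|^2$. We have
\[
|F_{L'}(x')-F_{L'}(x'')|\le|x'-x''|\,(Q(x')+Q(x'')),
\]
where $Q(x')$ is the supremum of $|\nabla F_{L'}|+|F_{L'}|/L'$ over $B(x',L')$. By \eqref{static} and Sobolev's inequality, $\IE Q^2\les L'^{-3}$. Hence
\[
\|\one_{s+r<\tau}F'(x_{s+r})-\one_{s<\tau}F'(x+rv)\|_1\les L_1^{-3/2}h\Theta+L_1^{-1/2}h^{1/2}.
\]
Making this replacement in \eqref{taylor} costs $O(S_LL^{0.2-12\beta})$.

All the remaining fields are evaluated on the straight line. We use \eqref{liouville} and apply Lemma~\ref{l:mix} in the ball $B(y,h|v|/2)\subset H_z\cap B(x,C_0h)$. The first term of \eqref{taylor} is $O(\ep^{0.4})$. In the second, with $\sigma=h-r$,
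\[
\mu\int|\nabla^jK_L(y-c)|\,|K'(y-\sigma v-c)|\,dc\les\frac{L^{1-j}}{\lambda(L+\sigma)^2}.
\]
So the products of fields may be replaced by their means, with total error $O(\ep^\delta)$. Put $\sC_L=(\lambda L)^{-1}\sC(\cdot/L)$. The means are
\begin{align*}
\IE[\nabla^jF_L(y)\otimes F'(y-\sigma v)]&=\nabla^j\sC_L*(\phi_{L_1}-\phi_{L_2})(\sigma v)\\
&=\nabla^j\sC_L(\sigma v)+O(L^{-0.8-j}).
\end{align*}
The last error contributes $O(L^{0.2-4\beta})$. By \eqref{kubo}, the main term is $\lambda^{-1}(\log2)\cM\psi(v)$. This proves \eqref{outer} and Proposition~\ref{p:main}. \qed

\subsection{Removal of the Gaussian potential and of the cutoff}\label{s:remove}
For $0\le\alpha\le1$, let $z^\alpha$ be the motion under $K^b*\tilde\omega-\alpha\eta\nabla W$, and let $U$ be a potential for this force. So far we have studied $z^1$.

\begin{proposition}\label{p:remove}
The motion $z^0$ converges in law to the Landau diffusion.
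\end{proposition}

\begin{proof}
Fix $\kappa>0$ and choose $\theta_0,\theta_1$ as in Proposition~\ref{p:noisy}. Put $h=h_0$ and $n_*=\lfloor T/h\rfloor$. Since $T$ is arbitrary, it is enough to consider the blocks $[nh,(n+1)h]$ with $n<n_*$.

Cover $D$ by a grid of cubes of side $\ep^{n_1}$, with $n_1$ to be chosen. We condition on $z_0$, on $W$, on the charges outside the grid, and on the number and values of the charges in each cube. The vector $\mathbf c$ of their positions is then uniform in a product $\mathcal Q$ of cubes. Let $\mathcal Q'$ be obtained by removing a layer of width $\ep^{n_1+3}$ from each cube. Then $\mathbf c\in\mathcal Q'$ with probability $1-O(\mu\ep^3)$.

For $\zeta=(x,\hat v)\in\IR^3\times S^2$, start a particle at $x$ in the direction $\hat v$ with the speed given by $|v|^2=|v_0|^2-2(U(x)-U(x_0))$. Let $\Phi(\zeta;\mathbf c,\alpha)$ be its position and direction at time $h$. By conservation of energy, the positions and directions of $z^\alpha$ at the times $nh$ are obtained by iterating $\Phi$. We call this sequence the skeleton $\gamma^\alpha(\mathbf c)$. For an arbitrary sequence $\gamma=(\zeta_n)_{n\le n_*}$, with $\zeta_0$ given by $z_0$, put
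\[
\Phi_\gamma(\mathbf c,\alpha)=\big(\Phi(\zeta_n;\mathbf c,\alpha)\big)_{n<n_*}.
\]
Each component involves only one block, so instability does not accumulate in $\Phi_\gamma$. We use maximum norms and local charts on $S^2$.

Let $\cO$ be the open set of sequences $\gamma$ for which there is a linear map $\mathsf T$ of norm at most one, from $\IR^{5n_*}$ to the space of displacements of $\mathbf c$, such that the following hold on $\overline{\mathcal Q}\times[0,1]$.
\begin{enumerate}
\item[(a)] $\Phi_\gamma$ is defined, and in the $n$th block the velocity differs from $|v_0|\hat v_n$ by less than $2\kappa$.
\item[(b)] The norms of $\partial_{\mathbf c}\Phi_\gamma$, $\partial_{\mathbf c}^2\Phi_\gamma$, $\eta^{-1}\partial_\alpha\Phi_\gamma$ and $\eta^{-1}\partial_\alpha\partial_{\mathbf c}\Phi_\gamma$ are less than $\ep^{-C_1}$.
\item[(c)] $(\partial_{\mathbf c}\Phi_\gamma)\mathsf T$ has an inverse of norm less than $\ep^{-C_1}$.
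\end{enumerate}
Call a realization \emph{good} if $\Omega_0$ holds, $\mathbf c\in\mathcal Q'$, and the motion $z^1$ has three properties: $\tau=T$, the conclusion of Lemma~\ref{l:enc}(iii) holds, and the velocity in each block stays within $\kappa$ of $|v_0|\hat v_n$. By Proposition~\ref{p:noisy}, this has probability at least $1-\kappa-o(1)$. We claim that $C_1$, $n_1$ and $n_0$ can be chosen so that $\gamma^1\in\cO$ for every good realization. In what follows, the exponents $C$ do not depend on $n_0$, $n_1$, or the integer $p'$ introduced below.

\medskip\noindent\emph{Step 1: polynomial bounds.}
Consider one block of a good trajectory. Let $t_i$ be the times of closest approach to the at most two charges that come within $2\rho$. Put $\varsigma(t)=\min(h,\,b+\min_i|t-t_i|)$. Along the path $|\nabla F|\le g_1+C\ep\varsigma^{-3}$. For a solution of the linearized equation $\ddot w=\nabla F\,w$, the quantity $|w|/\varsigma+|\dot w|$ therefore has logarithmic derivative at most $C/\varsigma+hg_1$ in absolute value. By \eqref{tube}, the integral of this over the block is at most $C\lambda$. So the linearized flow between any two times of the block has norm at most $\ep^{-C}$.

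The derivatives of the force in $x$ and $\mathbf c$ up to second order, and the dimension of $\mathbf c$, are also at most $\ep^{-C}$. Duhamel's formula gives (b) at the good configuration. If $n_0$ and $n_1$ are large, a continuity argument extends (a) and (b) to $\overline{\mathcal Q}\times[0,1]$.

\medskip\noindent\emph{Step 2: controls.}
Divide each block into seven equal parts. In at least one of them the path stays $2\rho$ away from all charges. Let $t_*$ be its midpoint and $t_+$ its endpoint. Use coordinates $(\sigma,y)\in\IR\times\IR^2$ centered at $x_{t_*}$, with axis $v_{t_*}$ and unit of length $R_1$.

Moving a charge adds a dipole to the potential. We describe the effect of an added potential $u$ by five integrals along the axis:
\begin{equation}\label{five}
\int\nabla_yu\,d\sigma,\qquad \int\sigma\nabla_yu\,d\sigma,\qquad \int u\,d\sigma .
\end{equation}
For a dipole at $(\sigma,y)$, these are, up to nonzero constant factors, the derivatives in the direction of the dipole of
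\[
y/|y|^2,\qquad \sigma y/|y|^2,\qquad \log|y| .
\]
These five functions are analytic off the axis. Their singularities on the axis show that they are linearly independent modulo polynomials on every open set. Hence, for any $p'\ge2$, there are finitely many points off the axis at which dipoles can produce arbitrary values of \eqref{five} and of all the moments of orders $1,\dots,p'$. This remains true, with bounded dipoles, when the points are moved by $o(1)$.

By Lemma~\ref{l:bounds}(i), there are charges within $R_0/R_1=o(1)$ of these points. We thus obtain displacements of these charges, linear in a parameter $\mathsf t\in\IR^5$ and of size $O(R_1|\mathsf t|)$, with two properties. The first variation of the potential has the form $(\ep/R_1)u$, where the integrals \eqref{five} of $u$ equal $\mathsf t$. And all its moments up to order $p'$ vanish. Doing this in every block defines $\mathsf T$.

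Outside the chosen part of the block, the whole trajectory is at distance $\gtrsim h$ from $x_{t_*}$, since $\tau=T$. There the variations of the potential and of the force are $O(\ep^{\delta p'-C}|\mathsf t|)$. By Step 1, the off-diagonal blocks of $(\partial_{\mathbf c}\Phi_\gamma)\mathsf T$ have total norm $O(\ep^{\delta p'-C})$.

Inside the chosen part, the path is within $\rho=o(R_1)$ of the axis and its velocity is $v_{t_*}+o(1)$. The term $\nabla F\,w$ causes a relative error $O(\ep^{\beta/3}h/R_1)=o(1)$ on the scale $R_1$. Hence the transverse part of $R_1\dot w(t_+)/\ep$ and the vector $(w(t_+)-(t_+-t_*)\dot w(t_+))/\ep$ equal the integrals \eqref{five}, up to factors $\pm|v_{t_*}|^{-j}$ and an error $o(|\mathsf t|)$. By Step 1, the variation $(w,\dot w)$ at the end of the block has norm at least $\ep^C|\mathsf t|$. By conservation of energy, the variation of the speed there is at most $\ep^{-C}|w|+O(\ep^{\delta p'-C}|\mathsf t|)$. So, for $p'$ large, the variation of position and direction alone has norm at least $\ep^C|\mathsf t|$.

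Each diagonal $5\times5$ block therefore has an inverse of norm at most $\ep^{-C}$. For $p'$ large the off-diagonal blocks are negligible, and (c) holds at the good configuration. By (b), it holds on $\overline{\mathcal Q}\times[0,1]$ if $n_1$ and $n_0$ are large. This proves the claim.

\medskip\noindent\emph{Step 3: change of variables.}
Fix any $\gamma\in\cO$. The flow
\[
\frac{d\mathbf c}{d\alpha}=-\mathsf T\big((\partial_{\mathbf c}\Phi_\gamma)\mathsf T\big)^{-1}\partial_\alpha\Phi_\gamma
\]
keeps $\Phi_\gamma$ constant. Its velocity and its divergence are at most $\eta\ep^{-C}$. We now take $n_0$ large compared with $n_1$. Then the flow from $\alpha=1$ to $\alpha=0$ maps $\mathcal Q'$ injectively into $\mathcal Q$, with Jacobian $1+o(1)$. Hence, for all $g\ge0$,
\[
\int_{\mathcal Q'}g(\Phi_\gamma(\mathbf c,1))\,d\mathbf c\le(1+o(1))\int_{\mathcal Q}g(\Phi_\gamma(\mathbf c,0))\,d\mathbf c,
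\]
uniformly in $\gamma$ and $g$. Let $j_\iota$ be an approximate identity on $\IR^3\times S^2$ with support of radius $\iota$, and take $g((\zeta_n')_n)=\prod_nj_\iota(\zeta_n',\zeta_{n+1})$. Multiply by a nonnegative $\Psi\in C_c(\cO)$, integrate over $\zeta_1,\dots,\zeta_{n_*}$, and let $\iota\to0$ with $\ep$ fixed. The integrations concentrate successively on the exact skeletons, so
\[
\int_{\mathcal Q'}\Psi(\gamma^1(\mathbf c))\,d\mathbf c\le(1+o(1))\int_{\mathcal Q}\Psi(\gamma^0(\mathbf c))\,d\mathbf c .
\]
Here $\Psi$ is taken to be zero if the skeleton is not defined. By monotone convergence, the inequality extends to $\Psi\one_\cO$ for every bounded continuous $\Psi\ge0$.

By (a), a path whose skeleton lies in $\cO$ exists on $[0,n_*h]$, and is determined within $O(\kappa)$ by $z_0$ and the skeleton. We remove the conditioning. For every Lipschitz functional $0\le\Psi\le1$ of the path we obtain
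\[
\IE\Psi(z^1)\le\IE\Psi(z^0)+C\kappa+o(1),
\]
with $C$ independent of $\kappa$. The same holds for $1-\Psi$. We apply Proposition~\ref{p:noisy} and let $\kappa\to0$.
\end{proof}

It remains to remove the cutoff $b$. By Proposition~\ref{p:remove}, the motion $z^0$ has $\tau=T$ with probability at least $1-\kappa-o(1)$, for suitable $\theta_0,\theta_1$. By Lemma~\ref{l:enc}(i) with $\eta=0$, the probability that $\tau=T$ and $z^0$ comes within $b$ of a charge is $O(\mu b^2)=O(\lambda^{-1/3})$. At distance greater than $b$ from all charges we have $K^b*\tilde\omega=K*\tilde\omega$, since $K-K^b$ is odd and supported in $B(0,b)$. So $z^0$ solves \eqref{newton} on $[0,T]$ with probability tending to one. This proves Theorem~\ref{thm}. \qed

\end{document}
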